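\documentclass[a4paper,12pt]{amsart}
\usepackage{a4wide,amssymb,amsmath,amsthm}

\newcommand{\C}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal O}
\newcommand{\Cc}{\mathcal C}
\newcommand{\EE}{\mathcal E}
\newcommand{\FF}{\mathcal F}
\newcommand{\GG}{\mathcal G}
\newcommand{\HH}{\mathcal H}
\newcommand{\YY}{\mathcal Y}
\newcommand{\hh}{\mathfrak h}
\newcommand{\fM}{\mathfrak M}
\newcommand{\fP}{\mathfrak P}
\newcommand{\fX}{\mathfrak X}
\newcommand{\one}{\mathbf 1}
\newcommand{\red}{\mathrm{red}}
\DeclareMathOperator{\ide}{id}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ext}{ext}
\DeclareMathOperator{\RHom}{RHom}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
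\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem*{introthm}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{convention}{Conventions}

\begin{document}

\title[Cycles of all codimensions on double EPW cubes]{Cycles of all codimensions on double EPW cubes and their higher--dimensional analogues}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the Chow motive of every double EPW cube, together with the action of the covering involution. Double EPW cubes belong to an infinite series of $20$--dimensional families of hyperk\"ahler varieties with an anti--symplectic involution, coming from Gushel--Mukai fourfolds. For every member of every family in the series, we describe the invariant and anti--invariant parts of the motive in terms of even and odd tensor powers of one motive of K3 type. This proves, for these involutions, both parts of a conjecture of Bloch--Beilinson type formulated by Laterveer. There are consequences for the Chow rings of the quotients, and for hard Lefschetz modulo rational equivalence.
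\end{abstract}

\maketitle

\section{Introduction}

Let $A^\ast(X)$ be the Chow ring with rational coefficients of a complex hyperk\"ahler variety $X$. Beauville \cite{Be} expects it to carry a bigrading $A^\ast_{(\ast)}(X)$ which splits the conjectural Bloch--Beilinson filtration. An anti--symplectic involution multiplies holomorphic $2s$--forms by $(-1)^s$, and this suggests the following.

\begin{conjecture}[{\cite[Conjecture 1.1]{La}}]\label{conj}
If $\dim X=2n$, an anti--symplectic involution of $X$ acts as $(-1)^s$ on $A^{2s}_{(2s)}(X)$ and on $A^{2n}_{(2s)}(X)$, for all $s$.
\end{conjecture}

Laterveer \cite{La} tested this on the double EPW cubes of \cite{IKKR}, which form a $20$--dimensional family of sixfolds. He treated the general member of one divisor in this family, where the sixfold is birational to a Hilbert scheme. There he proved the prediction for $A^6_{(2)}$ and, up to a projector, for $A^2_{(2)}$. He asked for an extension to all double EPW cubes.

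Later work has mostly concerned fourfolds or zero--cycles. Double EPW sextics are studied in \cite{LV}, \cite{Zh}, and double EPW quartics in \cite{Maz}. Li, Yu and Zhang \cite{LYZ} treat zero--cycles on large classes of moduli spaces attached to (twisted) K3 surfaces. Their results do not reach varieties of Picard number one and dimension at least six, such as the very general double EPW cube.

This paper is about the action on the whole Chow motive, and hence on cycles of every codimension. For each integer $n=a^2+b^2+1$ with $a,b$ coprime, Perry, Pertusi and Zhao \cite{PPZ} construct a locally complete family of polarized varieties of $K3^{[n]}$ type, of degree $2n-2$ and divisibility $n-1$. We say that $(X,h)$ is \emph{of GM type} if it is a polarized deformation of one of these. Such a variety has an anti--symplectic involution $\iota$ fixing $h$. Double EPW sextics ($n=2$) and double EPW cubes ($n=3$) are of GM type, and for them $\iota$ is the covering involution.

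\begin{introthm}[=theorem \ref{main}]
Let $X$ be any variety of GM type, of dimension $2n$. Then $X$ has a multiplicative Chow--K\"unneth decomposition $\hh(X)=\bigoplus\hh^{2d}(X)$, preserved by $\iota$, with the following property. Put $t=\hh^2(X)^-(1)$. Then $\hh^{2d}(X)^{\pm}$ is a direct summand of a sum of motives
\[ t^{\otimes r}(-d)\ ,\qquad r\le\min(d,2n-d)\ ,\quad (-1)^r=\pm1\ .\]
Both parts of conjecture \ref{conj} hold for $(X,\iota)$ and this decomposition.
\end{introthm}

For sixfolds we can write down all the summands.

\begin{introthm}[=theorem \ref{cube}]
For every double EPW cube $X$ one has
\[\begin{split}
\hh^2(X)(1)\cong\hh^{10}(X)(5)&\cong \one\oplus t\ ,\\
\hh^4(X)(2)\cong\hh^{8}(X)(4)&\cong \one^{\oplus2}\oplus t^{\oplus 2}\oplus\Sym^2t\ ,\\
\hh^6(X)(3)&\cong \one^{\oplus2}\oplus t^{\oplus2}\oplus t^{\otimes2}\oplus\Sym^3t\ ,
\end{split}\]
and $\iota$ acts as $(-1)^r$ on the summands of degree $r$ in $t$.
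\end{introthm}

As a consequence, the multiplicative statements of \cite[Corollary 5.1]{La} hold for all EPW cubes, and indeed for all the quotients $X/\iota$ (corollary \ref{cor}). We also answer the hard Lefschetz question \cite[Remark 3.6(i)]{La} for all double EPW cubes (corollary \ref{hard}).

We do not prove conjecture \ref{conj} for arbitrary involutions. For example, those with invariant lattice $\langle2\rangle$ are not covered when $n\ge3$. Nor do we prove Murre's conjectures for our decomposition.

A very general $X$ of GM type is a moduli space of stable objects on a Gushel--Mukai fourfold $Y$. Markman's formula \cite{Ma} expresses its diagonal through the universal family, and B\"ulles \cite{Bu} observed that this bounds the motive. To control the grading as well, we show that all integrals of tautological classes over $X$, viewed as cycles on powers of $Y$, are polynomials in one projector (theorem \ref{taut}). For Hilbert schemes, results of this kind go back to \cite{EGL}. We start from double EPW sextics, using Voisin's method of spread \cite{Vo}, and reach the larger moduli spaces by forming extensions. For EPW cubes this step is elementary. In general it requires a wall--crossing in the manner of Thaddeus \cite{Th}, which we carry out by non--abelian localization \cite{HL1}, as in \cite{KM}. The principle that a second trivial obstruction kills the wall--crossing terms is familiar from reduced virtual classes \cite{KL}, \cite{Jo}.

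\begin{convention}
We work over $\C$, and Chow groups have rational coefficients. Motives are contravariant, and $A^i(P)=\Hom(\one(-i),P)$. Superscripts $\pm$ denote the eigenspaces of an involution. For families of complexes on $Y$, $\RHom$ is taken relative to the parameter spaces. If $z$ is a cycle on $S$ and $x$ a cycle on $S\times Z$, then $\int_zx$ is the push--forward of $z\cdot x$ to $Z$.
\end{convention}

\section{Preliminaries}

\subsection{MCK decomposition}
A Chow--K\"unneth decomposition of $X$ is a decomposition $\hh(X)=\bigoplus\hh^k(X)$ lifting the grading of cohomology. Following \cite{SV}, it is \emph{multiplicative} (MCK) if the product $\hh^k\otimes\hh^l\to\hh$ factors through $\hh^{k+l}$. The groups $A^i_{(j)}(X):=A^i(\hh^{2i-j}(X))$ then make $A^\ast(X)$ a bigraded ring.

\subsection{Special Gushel--Mukai fourfolds}
Let $V=\mathrm{Gr}(2,5)\cap\PP^7$ be the smooth quintic del Pezzo fourfold, with hyperplane class $H$. Its motive is a sum of Tate motives, and its even Betti numbers are $1,1,2,1,1$. Let $B=H^0(V,\OO(2))$, and let $\YY\to B$ be the family of double covers $y^2=Q$ of $V$. Its smooth members are the special Gushel--Mukai fourfolds.

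We fix a very general member $Y$, with deck transformation $\delta$. In particular, $Y$ is a base change of the generic fibre $Y_K$, where $K=\overline{\QQ}(B)$. Put
\[ \pi=\tfrac12(\Delta_Y-\Gamma_\delta)\ ,\qquad t=(Y,\pi,2)\ .\]
Then $t$ is self--dual, and $\hh(Y)=\hh(V)\oplus t(-2)$. The realization $T$ of $t$ has weight $0$ and Hodge numbers $(1,20,1)$. A general Gushel--Mukai fourfold has a special period partner, so the period map of $\YY\to B$ is dominant \cite{DK1}, \cite{DK2}. Hence the Hodge group of $T$ is $SO(T)$.

For each partition of $\{1,\dots,r\}$ into pairs, multiply the pull--backs of $\pi$ along the corresponding projections $Y^r\to Y^2$. Let
\[ R_r\subset A^{2r}(Y^r) \]
be the span of these products; thus $R_0=\QQ$, and $R_r=0$ for $r$ odd. Viewed as morphisms between tensor powers of $t$, these cycles are closed under composition and tensor product. By classical invariant theory,
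\begin{equation}\label{inv}
R_r\ \xrightarrow{\ \cong\ }\ \{\text{Hodge classes in }T^{\otimes r}\}\qquad\text{for }r<22\ .
\end{equation}

\begin{lemma}\label{basic}
(i) For $\beta\in A^{>0}(V)$ one has $p_1^\ast\beta\cdot\pi=0$.

(ii) For $S$ smooth projective and $c\le2$ one has $A^c(S\times Y)^-=0$.
\end{lemma}

\begin{proof}
(i) On $Y$, the class $H$ is represented by the ramification divisor, which is fixed pointwise. This settles the case $\beta=H$.

The variety $V$ parametrizes the $2$--planes in $\C^5$ isotropic for a pencil of skew forms, all of rank $4$. Write $\perp$ for orthogonality with respect to the whole pencil. If $k$ spans the kernel of one of the forms, then $P=\PP(k\wedge k^\perp)$ is a plane in $V$. Its class is not proportional to $H^2$, as otherwise $P^2=1/5$. So $H$ and $P$ generate the ideal $A^{>0}(V)$.

These planes form a non--constant family over $\PP^1$, so the discriminant of $Q|_P$ is a section of a line bundle of positive degree. Choose $P$ at which it vanishes. As $Q$ is general, $Q|_P$ has rank $2$, and the preimage $C\subset Y$ of $P$ is a quadric cone. This is a quotient variety with motive $\one\oplus\one(-1)\oplus\one(-2)$, on which $\delta$ acts trivially. Therefore $\Delta_C=\Gamma_{\delta|C}$ in $A_2(C\times C)$, which gives $p_1^\ast P\cdot\pi=0$.

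(ii) Since $A_0(Y)=\QQ$, the decomposition of the diagonal \cite{BS} shows that $t(-1)$ is effective. The effective motive $\hh(S)\otimes t(-1)$ has no $H^0$, no $H^1$, and no Hodge classes in $H^2$. Hence it has no cycles of codimension $\le1$.
\end{proof}

\subsection{Spread}

\begin{lemma}\label{spread}
Let $\alpha\in A^c(Y_K^r)$ be anti--invariant in each factor. If $r$ is odd, or $r=2$, or $(r,c)=(4,8)$, then $\alpha\in R_r$.
\end{lemma}

\begin{proof}
Extend $\alpha$ to a class on $\YY^{r/B}$ which is anti--invariant in each factor. The connected group $\mathbb G_m$ acts by $(Q,y)\mapsto(s^2Q,sy)$, and $s=-1$ acts as $\delta\times\dots\times\delta$. So this involution is trivial on Chow groups, and $\alpha=0$ for $r$ odd.

Call an index $i$ \emph{free} for $p\in V^r$ if some quadric vanishes at all $p_k$ with $k\ne i$, but not at $p_i$. Stratify the locus where $i$ is free so that, on each stratum, $\OO(1)$ is trivialized at $p_i$ and there is an algebraic family of such quadrics $q_p$ with $q_p(p_i)=1$. The substitution $Q\mapsto Q-y_i^2q_p$ identifies the part of $\YY^{r/B}$ over a stratum with $\{y_i=0\}\times\mathbb A^1$. The $i$th involution acts on $\mathbb A^1$ only, hence trivially on Chow groups. By the localization sequence, $\alpha$ is supported over the closure of the locus without a free index.

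For $r=2$ this locus is the diagonal of $V$, whose preimage consists of two copies of $\YY$. Now $\YY$ is an affine bundle over the total space of $\OO_V(1)$, so $A^\ast(\YY)=A^\ast(V)$. Lemma \ref{basic}(i) shows that $\alpha$ is a multiple of $\pi$.

For $r=4$, products of two linear forms show that there is a free index unless the points coincide in pairs, or are distinct and collinear. In the second case their line lies in $V$, since $V$ is cut out by quadrics. A line in $V$ is a flag $V_1\subset V_3\subset V_1^\perp$, and $\dim V_1^\perp=3$ away from the curve of kernels. So the lines form a family of dimension $4$.

It follows that the support of $\alpha$ in $Y^4$ has dimension at most $8$, and $\alpha$ is a combination of its $8$--dimensional components. Those of the first kind are products of copies of $\Delta_Y$ and $\Gamma_\delta$. Those of the second kind are swept out by fourth powers of smooth conics, the preimages of general lines, and are invariant under each of the four involutions. Projecting to the anti--invariant part gives $\alpha\in R_4$.
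\end{proof}

\subsection{Moduli spaces}
Let $\Cc\subset D^b(Y)$ be the Kuznetsov component. It is preserved by $\delta$, and its Serre functor is $[2]$. Its numerical Grothendieck group, with the form $-\chi$, is
\[ N=\mathbb Z\lambda_1\oplus\mathbb Z\lambda_2\ ,\qquad\lambda_1^2=\lambda_2^2=2\ ,\quad\lambda_1\cdot\lambda_2=0\ .\]
For $v\in N$ put $n_v=v^2/2+1$.

\begin{theorem}[{\cite[Theorems 1.4 and 1.5]{PPZ}}]\label{ppz}
There is a stability condition on $\Cc$ whose central charge is an isomorphism $N_{\mathbb R}\cong\C$. For primitive $v$, the moduli space $M_v$ of stable objects is a projective hyperk\"ahler variety of $K3^{[n_v]}$ type. The Mukai map identifies $H^2(M_v,\QQ)(1)$ with $T\oplus(v^\perp\cap N_\QQ)$.
\end{theorem}

For every $v\neq0$, the stack of semistable objects of class $v$ and given phase is of finite type and has a proper good moduli space \cite[Theorem 21.24]{BLMNPS}. The stable locus in this space is smooth of dimension $2n_v$. We write $\phi^+$ and $\phi^-$ for the largest and smallest Harder--Narasimhan phase.

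\begin{lemma}\label{stable}
(i) An object $E\in\Cc$ of class $\pm\lambda_i$ with $\ext^1(E,E)=4$ is stable.

(ii) If $E$ is stable, then $\delta^\ast E$ is stable of the same class and phase.
\end{lemma}

\begin{proof}
A semistable object of class $b\neq0$ has $\ext^1\ge b^2+2\ge4$. By Mukai's lemma \cite[Lemma 2.7]{HMS}, the classes $b_i$ of the Harder--Narasimhan factors of any $E$ satisfy $\sum(b_i^2+2)\le\ext^1(E,E)$. This proves (i).

For (ii), note that $\delta$ acts trivially on $N$, since $T$ contains no Hodge classes. We argue by induction on $v^2$, where $v$ is the class of $E$. If $\delta^\ast E$ were not stable, the inequality would show that all its stable factors have smaller square. Applying $\delta^\ast$ to its filtration would then contradict the stability of $E$. So $\delta^\ast E$ is stable, of phase $\phi(E)+2k$.

If $v^2=2$, then $k$ is constant on the connected space $M_v$, and $\delta^2=\ide$ forces $k=0$. Otherwise, choose a stable $A$ of class $a=\pm\lambda_i$ with $a\cdot v>0$ and $|\phi(A)-\phi(E)|<1$. Then $\chi(A,E)<0$, so $\Ext^1(A,E)$ and its dual $\Ext^1(E,A)$ are non--zero. Applying $\delta^\ast$ gives $|\phi(A)-\phi(\delta^\ast E)|\le1$, whence $k=0$.
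\end{proof}

Thus $\delta$ induces an involution $\iota$ of $M_v$. It fixes the ample generator $h$ of the Picard group and acts as $-1$ on $h^\perp\subset H^2$.

\begin{definition}
A polarized hyperk\"ahler variety is \emph{of GM type} if it is a polarized deformation of some $(M_v,h)$.
\end{definition}

By dominance of the period map, the varieties $M_v$ for varying $Y$ give very general members of their moduli component. By the Matsusaka--Mumford theorem, $\iota$ specializes to every member. It is the only automorphism acting as described on $H^2$, because automorphisms of varieties of $K3^{[n]}$ type act faithfully on $H^2$.

For $v^2=2$, the variety $M_v$ is a double EPW sextic \cite{OG}, \cite[Proposition 5.17]{PPZ}. All double EPW cubes are of GM type, with $v^2=4$ \cite[Corollary 1.3]{KKM}. In both cases $\iota$ is the covering involution, by the uniqueness just mentioned.

\subsection{Tautological classes}
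Let $\EE$ be a family of objects of $\Cc$ of class $v\ne0$ over a smooth projective $S$. Choose a homogeneous basis $\{\beta\}$ of $A^\ast(V)$. By lemma \ref{basic}(ii),
\[ \ch(\EE)=\sum_\beta a_\beta\times\beta+\sum_{k\ge1}\tau_k\ ,\qquad\tau_k\in A^{k+2}(S\times Y)^-=\Hom(t(-k),\hh(S))\ .\]
A \emph{monomial with $r$ legs} is a product
\[ x=a\,\tau_{k_1}\cdots\tau_{k_r}\ \in A^{2r+d}(S\times Y^r)\ ,\]
where each $\tau$ uses its own factor $Y$, and $a$ is a product of homogeneous components of the $a_\beta$. Its \emph{degree} is $d=\deg a+\sum k_i\ge r$. We also view $x$ as a morphism $t^{\otimes r}(-d)\to\hh(S)$. A \emph{tautological class} is a linear combination of monomials precomposed with elements of the spaces $R_m$. In particular, legs may be permuted or contracted in pairs.

Choose $E_v\in K_0(V)_\QQ$ whose pull--back has numerical class $v$, and put $\ell(\EE)=c_1(\RHom(E_v,\EE))/\chi(v,v)$. This class is tautological, and $e^{-\ell(\EE)}\ch(\EE)$ is unchanged when $\EE$ is twisted by a line bundle from $S$. We call $\EE$ \emph{normalized} if $\ell(\EE)=0$; this can always be achieved after a finite cover and a twist. On $M_v$ we always use the class $e^{-\ell}\ch$, which is defined even if the universal family is twisted. It is invariant under $\iota\times\delta$, so
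\begin{equation}\label{sign}
\iota^\ast x=(-1)^rx\qquad\text{for a monomial $x$ on $M_v$ with $r$ legs.}
\end{equation}

Consider two families $\EE,\EE'$ over $S,S'$. The Todd class of $Y$ comes from $V$. By Grothendieck--Riemann--Roch and lemma \ref{basic}(i), $\ch(\RHom(\EE,\EE'))$ is therefore a combination of products of components of $a_\beta$ and $a'_{\beta'}$, and of contractions $\langle\tau_k,\tau'_l\rangle$. Consequently
\begin{equation}\label{grr}
c_m\bigl(\pm\RHom(\EE,\EE')\bigr)\ \text{is a linear combination of classes}\ \langle x,x'\rangle\ .
\end{equation}
Here $x,x'$ are monomials with equally many legs, $\deg x+\deg x'=m$, and the legs of $x$ are contracted against those of $x'$.

\begin{theorem}[Markman \cite{Ma}]\label{markman}
Let $\EE_1,\EE_2$ be the universal families on the two factors of $M_v\times M_v$. Then $\Delta_{M_v}=c_{2n_v}(-\RHom(\EE_1,\EE_2))$ in the Chow ring.
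\end{theorem}

For stable complexes, twisted families and $2$--Calabi--Yau categories, see \cite{MZ}, \cite[Section 2.1]{Bu} and \cite[Section 5]{FFZ}.

\begin{definition}
Let $\EE$ be a normalized family over $S$, and let $z\in A_\ast(S)$, not necessarily homogeneous. The pair $(\EE,z)$ is \emph{good} if $\int_zx\in R_r$ for every $r$ and every monomial $x$ with $r$ legs. The same then holds for all tautological classes. We call $M_v$ good if this holds for its universal family and fundamental class.
\end{definition}

\section{Tautological integrals}

This section proves the technical result on which the rest of the paper depends.

\begin{theorem}\label{taut}
For every primitive $v\in N$, the variety $M_v$ is good.
\end{theorem}

The first two subsections suffice for double EPW cubes.

\subsection{Double EPW sextics}

\begin{proposition}\label{sextic}
If $v^2=2$, then $M=M_v$ is good.
\end{proposition}

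\begin{proof}
Lemma \ref{stable}(i) characterizes the objects parametrized by $M$, up to even shifts, by conditions defined over $K$. So the integrals of monomials are Galois invariant, and come from $Y_K^r$. By lemma \ref{spread}, they lie in $R_r$ when $r$ is odd or $r=2$. The same lemma gives $\int_M\tau_1^4\in R_4$. By theorem \ref{markman} and \eqref{grr},
\begin{equation}\label{four}
\ide_{\hh(M)}\ \text{is a combination of morphisms}\ x\circ{}^tx'\ ,
\end{equation}
where $x,x'$ are monomials with the same number of legs, which is at most $2$.

Let $y$ be a homologically trivial combination of monomials with one leg. The integrals $\int_Mx'y$ have at most three legs, so they vanish by \eqref{inv}. Hence $y=0$ by \eqref{four}. Since $H^4(M)=\Sym^2H^2(M)$, every morphism of Hodge structures $T(-d)\to H^{2d}(M)$ is a multiple of $h^{d-1}\tau_1$. The class $h$ is tautological by theorem \ref{ppz}. It follows that every monomial with $r\ge1$ legs is a multiple of some $h^k\tau_1^r$.

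Let $f\colon M\to\PP^5$ be the double cover of the sextic $M/\iota$. For an $\iota$--invariant class $y$ on $M\times Y^2$, the self--intersection formula for this hypersurface gives $f^\ast f_\ast y=12\,hy$. Take $y=\tau_1^2$, which is invariant by \eqref{sign}. We obtain
\[ 12\,h\tau_1^2=\sum_{i=0}^5h^i\times\int_Mh^{5-i}\tau_1^2\ \in\ \QQ\,h^3\times\pi\ .\]
So for $k\ge1$ and $r\ge2$, the class $h^k\tau_1^r$ is expressed through a monomial with $r-2$ legs. In particular $\int_Mh^k\tau_1^4\in R_4$ for all $k\ge0$.

Finally, apply \eqref{four} to $\tau_1^3$. By parity, only the $x'$ with one leg contribute, and for these $\int_Mx'\tau_1^3\in R_4$. Thus $\tau_1^3$ is expressed through monomials with one leg. The proposition follows by induction on the number of legs.
\end{proof}

\subsection{Extensions}\label{ssext}
Let $\mathcal K=[\mathcal K_0\to\mathcal K_1]$ be a complex of vector bundles in degrees $0,1$. Let $\rho\colon\PP(\mathcal K)\to(\text{base})$ be the zero locus of $\OO(-1)\to\mathcal K_1$ in $\PP(\mathcal K_0)$, with its virtual class. For $\xi=c_1(\OO(1))$ one has
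\begin{equation}\label{segre}
\rho_\ast\bigl(\xi^k\cap[\PP(\mathcal K)]^{\rm vir}\bigr)=c_{k+1-\rk\mathcal K}(-\mathcal K)\ .
\end{equation}

Let $w=u+v$, with $u$ primitive and $v$ not proportional to $u$. We suppose that the phases can be chosen with
\[ \phi_u<\phi_w<\phi_v<\phi_u+1\ .\]
For the other orientation, one reverses all arrows in what follows. Fix a smooth projective $S$, generically finite over $M_u$, on which the universal family becomes an untwisted normalized family $\GG$. Let $h_u$ be the pull--back of the polarization.

Let $\EE_v,\EE_w$ be normalized families of semistable objects over $S_v,S_w$, and let $z_v,z_w$ be cycles on these bases. By stability and Serre duality, the complexes in
\[ P_-=\PP\bigl(\RHom(\EE_v,\GG)[1]\bigr)\to S\times S_v\ ,\qquad P_+=\PP\bigl(\RHom(\GG,\EE_w)\bigr)\to S\times S_w \]
have amplitude $[0,1]$. Their ranks are $u\cdot v$ and $-u\cdot w$. Both spaces carry a universal triangle $\GG\to\EE\to\FF$ with classes $u,w,v$, where
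\[ \ch\EE=\ch\GG+e^{-\xi}\ch\EE_v\ \text{ on }P_-\ ,\qquad\ch\EE=e^{\xi}\ch\EE_w\ \text{ on }P_+\ .\]
Tautological classes on $P_\pm$ are formed from products of monomials of $\GG$ and $\EE$. They include $\xi$ and the virtual relative Todd classes $\td_\pm$. Integrals over $P_-$ and $P_+$ are taken against the virtual pull--backs of $[S]\times z_v$ and $[S]\times z_w$.

Fix a generator $\eta$ of $H^{3,1}(Y)$. For any family, let $\omega=\tau_1(\eta)$ be the resulting holomorphic $2$--form on the base. On $P_\pm$, $\omega$ refers to $\EE$.

\begin{lemma}\label{ext}
Assume that $M_u$ is good.

(i) If $(\EE_v,z_v)$ is good, then $\int_{P_-}g\in R_r$ for every tautological class $g$ with $r$ legs.

(ii) The virtual push--forward to $S_w$ of a tautological class on $P_+$ is tautological.

(iii) If $u\cdot v=0$, then $\int_{P_-}h_u(\omega\bar\omega)^{n_w}=c\int_{z_v}(\omega\bar\omega)^{n_v}$ with $c\ne0$.
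\end{lemma}

\begin{proof}
By \eqref{segre} and \eqref{grr}, $\rho_\ast$ of a tautological class is a combination of products of monomials from the two factors, with some legs contracted. Integrating over $S$ proves (ii). Integrating also against $z_v$ proves (i).

In (iii) we have $n_w=n_u+n_v-1$. The virtual class pushes forward to a divisor $D_u+D_v$, where $D_v$ comes from $S_v$ and, by theorem \ref{ppz}, $D_u$ is a non--zero multiple of $h_u$. Twisting does not affect $\tau_1$, so $\omega=\omega_u+\omega_v$. For reasons of Hodge type on $S$, the only term that survives is
\[ \binom{n_w}{n_v}^2\int_Sh_uD_u(\omega_u\bar\omega_u)^{n_u-1}\cdot\int_{z_v}(\omega_v\bar\omega_v)^{n_v}\ .\]
The first integral is non--zero by the Hodge--Riemann relations.
\end{proof}

\begin{proposition}\label{six}
If $w^2=4$, then $M_w$ is good.
\end{proposition}

\begin{proof}
Write $w=u+v$ with $u^2=v^2=2$ and $u\cdot v=0$. Take $S_v$ generically finite over $M_v$, and $z_v=[S_v]$.

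Every non--split extension $G\to E\to F$ with $G\in M_u$ and $F\in M_v$ is stable. Indeed, $u,v$ is a basis of $N$, so the only possible Harder--Narasimhan filtration has a stable subobject $F'$ of class $v$. As $\Hom(F',G)=0$, the map $F'\to F$ would be an isomorphism and would split the extension.

We thus have a morphism $e\colon P_-\to M_w$. The virtual dimension of $P_-$ is $7$, so $e_\ast(h_u\cap[P_-]^{\rm vir})$ is a multiple of $[M_w]$. It is non--zero by lemma \ref{ext}(iii). Monomials on $M_w$ pull back to tautological classes, and we conclude by proposition \ref{sextic} and lemma \ref{ext}(i).
\end{proof}

\subsection{Wall--crossing}
In general the extensions parametrized by $P_-$ are not all stable, and non--primitive classes intervene. The next proposition replaces the morphism $e$.

\begin{proposition}\label{wall}
For each $w\ne0$ one can choose a normalized family $\EE_w$ of semistable objects over a smooth projective, possibly disconnected $S_w$, and a cycle $z_w$ on $S_w$, with the following properties.

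(i) If $w$ is primitive, $z_w$ pushes forward to $\td(M_w)\cap[M_w]$.

(ii) For $w=u+v$ as in subsection \ref{ssext}, and every tautological expression $g$ in $\GG$ and $\EE$,
\[ \int_{P_+}g\cdot\td_+=\int_{P_-}g\cdot\td_-\ .\]
\end{proposition}

The proof uses the virtual non--abelian localization theorem. We need only the following qualitative form of it.

\begin{theorem}[{Halpern-Leistner \cite[Section 5]{HL1}, \cite{HL2}}]\label{loc}
Let $\fX$ be a quasi--smooth derived stack of finite type with affine diagonal, and let $\mathfrak S\subset\fX$ be a $\Theta$--stratum with centre $\mathfrak Z$. Let $Z$ be a quasi--smooth derived scheme and $f$ a perfect complex on $\fX\times Z$. The direct image on $Z$ of the local cohomology of $f$ along $\mathfrak S\times Z$ has a finite filtration whose graded pieces are direct images of perfect complexes on $\mathfrak Z\times Z$.
\end{theorem}

\begin{proof}[Proof of proposition \ref{wall}]
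\emph{Step 1: reduced stacks.}
The derived stack $\fM$ of objects of $\Cc$ without negative self--extensions is quasi--smooth, with obstruction spaces $\Ext^2(E,E)$. We remove a trivial obstruction using the Abel--Jacobi map of \cite{Pr}; compare \cite{STV} for K3 surfaces.

For a family $\EE$ over a derived stack $\fX$, the class $\int_Y\eta\cdot\ch_2(\EE)$ lies in $H^0(F^1\mathrm{DR}(\fX))$, where $\mathrm{DR}$ is the Hodge--completed de Rham complex. As $\mathrm{DR}$ computes Betti cohomology, the map $H^{-1}(\fX,\OO)\to H^0(F^1\mathrm{DR}(\fX))$ is bijective. We obtain a class $\varepsilon(\EE)\in H^{-1}(\fX,\OO)$, additive in exact triangles. Its differential on $\Ext^2(E,E)$ is the semiregularity map paired with $\eta$ \cite{Pr}. Now $\eta$ spans $HH_2(Y)=HH_2(\Cc)$, and so gives the isomorphism between $[2]$ and the Serre functor of $\Cc$. The differential is therefore the Serre trace, which is non--zero for $E\ne0$.

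View $\varepsilon$ as a map to $\operatorname{Spec}\C[\varepsilon]$, with $\deg\varepsilon=-1$, and let $\fX^\red$ be the fibre over $\operatorname{Spec}\C$. It has the same classical truncation as $\fX$, and there is an exact triangle
\begin{equation}\label{eps}
\OO_{\fX^\red}[1]\to\OO_\fX\to\OO_{\fX^\red}\ .
\end{equation}
If $\fX$ is quasi--smooth and $d\varepsilon$ is non--zero on each obstruction space, then $\fX^\red$ is quasi--smooth. This applies to the stack $\fM_a$ of semistable objects of class $a\ne0$ and given phase. For primitive $a$, the stack $\fM_a^\red$ is a smooth $\mathbb G_m$--gerbe over $M_a$.

Call a quasi--smooth stack $\fX$ \emph{admissible} if direct image along $\fX\times Z\to Z$ preserves perfect complexes for all quasi--smooth $Z$. The condition is local on $Z$ and stable under products. It holds for $\fM_a^\red$, because of the proper good moduli space. For $\fX$ admissible, $Z$ smooth projective and $f$ perfect on $\fX\times Z$, let $\chi(\fX,f)\in K_0(Z)$ be the class of the direct image.

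\smallskip
\emph{Step 2: stacks of triangles.}
Let $x\in N$ have phase in $(\phi_u,\phi_u+1)$, and let $\theta\in[\phi_x,\phi_{x-u}]$. Let $\fP_x(\theta)$ be the derived stack of triangles
\[ \GG_s\to E\to F\to\GG_s[1]\ ,\qquad s\in S\ ,\quad[E]=x\ ,\quad\phi^+(E)\le\theta\le\phi^-(F)\ ,\]
whose first and last arrows are non--zero. (One of these arrows could only vanish at an endpoint of the interval.)

The phases of $E$ lie in $[\phi_u,\theta]$. A non--zero map $E\to\GG_s$ cannot factor through $F$, so it would split the triangle. Hence $\Hom(E,\GG_s)=0$, and $\HH=\RHom(\GG,\EE)$ has amplitude $[0,1]$. Thus $\fP_x(\theta)$ is open in the total space of $\HH$ over a finite type open substack of $S\times\fM$. It is quasi--smooth, and its obstruction spaces surject onto $\Ext^2(E,E)$. We reduce it using $\varepsilon(\EE)$. This equals $\varepsilon(\FF)$, since $H^{-1}(S,\OO)=0$.

For $\theta>\phi_x$, let $\fP_x(\theta^-)$ be the open substack where $\phi^+(E)<\theta$. For $\theta<\phi_{x-u}$, let $\fP_x(\theta^+)$ be the open substack where $\phi^-(F)>\theta$. Only finitely many Harder--Narasimhan types of $E$ and $F$ occur. So there are $\phi_x=\theta_0<\dots<\theta_m=\phi_{x-u}$ with
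\begin{equation}\label{chambers}
\fP_x(\theta_i^+)=\fP_x(\theta_{i+1}^-)\ .
\end{equation}

The stack $\fP_x(\phi_x)$ is the complement of the zero section in the total space of $\HH$ over $S\times\fM_x$. Replacing $E$ by $E\otimes\OO(1)$ identifies $\PP(\HH)$ with $\fP_x(\phi_x)\times B\mathbb G_m$. Complexes on $\fM_x$ decompose according to the weight of the scalar automorphisms, and only weight zero contributes to cohomology. So $\fP_x(\phi_x)^\red$ is admissible, and
\begin{equation}\label{end}
\chi\bigl(\fP_x(\phi_x)^\red,f\bigr)=\chi\bigl(S\times\fM_x^\red,R\rho_\ast f\bigr)\ .
\end{equation}
Here $R\rho_\ast f$ is the direct image from $\PP(\HH)$. It is perfect, has weight zero, and commutes with base change. The same holds at the endpoint $\phi_{x-u}$, with $\RHom(\FF,\GG)[1]$ over $S\times\fM_{x-u}$.

\smallskip
\emph{Step 3: the walls contribute nothing.}
We claim that all the stacks $\fP_x(\theta)^\red$ and $\fP_x(\theta^\pm)^\red$ are admissible, and that
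\begin{equation}\label{nowall}
\chi\bigl(\fP_x(\theta)^\red,f\bigr)=\chi\bigl(\fP_x(\theta^\pm)^\red,f\bigr)\ .
\end{equation}
We use induction on the distance from $x$ to the line $\mathbb Ru$.

Outside $\fP_x(\theta^-)$, the object $E$ has a first Harder--Narasimhan factor $A\to E$ of phase $\theta$. Let $a$ be its class. Let $E',F'$ be the cones of $A\to E$ and $A\to F$, so that there is a triangle $\GG_s\to E'\to F'$. We have $\phi^+(E')<\theta$, and $\phi^-(F')\ge\theta$ is equivalent to $\phi^-(F)\ge\theta$. Moreover $E'\ne0$ because $\theta>\phi_x$, and $F'\ne0$ because the original triangle is not split. Since $u$ is primitive, this excludes $x-a\in\mathbb Ru$. The new triangle therefore belongs to $\fP_{x-a}(\theta^-)$, and $x-a$ is closer to $\mathbb Ru$ than $x$ is.

Give $A$ weight $1$ and the new triangle weight $0$. By uniqueness and semicontinuity of Harder--Narasimhan filtrations, the loci with fixed $a$, taken in order of decreasing $a$, are $\Theta$--strata (cf. \cite{HL3}). Their centres are $\fM_a\times\fP_{x-a}(\theta^-)$. Dually, the last Harder--Narasimhan factor $F\to A$, given weight $-1$, stratifies the complement of $\fP_x(\theta^+)$, with centres $\fM_a\times\fP_{x-a}(\theta^+)$.

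These strata induce $\Theta$--strata of $\fP_x(\theta)^\red$. By additivity, their centres $\mathfrak Z$ are the zero loci of $\varepsilon(A)+\varepsilon(E')$ in the above products. The function $\varepsilon(A)$ is still available on $\mathfrak Z$, and its zero locus is
\[ \fM_a^\red\times\fP_{x-a}(\theta^\pm)^\red\ ,\]
which is admissible by induction. By \eqref{eps}, the direct image of any perfect complex on $\mathfrak Z\times Z$ is an extension of some perfect complex $C$ by $C[1]$. It is thus perfect, with class zero.

By theorem \ref{loc}, if one side of \eqref{nowall} is admissible then so is the other, and equality holds. Starting from \eqref{end} and using \eqref{chambers}, we obtain the claim.

\smallskip
\emph{Step 4: the cycles $z_w$.}
We choose $(S_w,\EE_w,z_w)$ such that
\begin{equation}\label{rep}
\ch\chi(\fM_w^\red,f)=\int_{z_w}\ch(f)
\end{equation}
for all smooth projective $Z$ and all perfect $f$ of weight zero on $\fM_w\times Z$. For primitive $w$, Grothendieck--Riemann--Roch shows that a cycle as in (i) will do.

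For general $w$, choose a stable object $G$ of primitive class, with phase in $(\phi_w-1,\phi_w)$ and $\chi(G,w)>0$. Apply steps 2 and 3 to this single object, with $S$ a point. As $\rk\HH>0$, the Koszul complex gives $R\rho_\ast\OO=\OO$. Therefore
\[ \chi(\fM_w^\red,f)=\chi\bigl(\fP_w(\phi_w^+)^\red,f\bigr)\ .\]
The classical truncation $P$ of the stack on the right parametrizes maps $G\to E$, with $E$ semistable, which factor through no proper subobject of the same phase. These have no automorphisms.

We check that the algebraic space $P$ is proper. The classical total space of $\HH$ is affine over $\fM_w$, and has the same good moduli space because $\HH$ has weight one. A filtration of a point $G\to E$ is a filtration of $E$ by subobjects of phase $\phi_w$ for which $G$ maps to the part of weight $\ge0$. The weight of $\det\HH$ on it is $\sum_ii\,\chi(G,\mathrm{gr}^iE)$, and $\chi(G,\mathrm{gr}^iE)>0$ when $\mathrm{gr}^iE\neq0$. By the Hilbert--Mumford criterion, $P$ is the relative semistable locus for $\det\HH$. So it is projective over the good moduli space of $\fM_w$, and hence proper.

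By d\'evissage, Chow's lemma and resolution of singularities, the virtual structure sheaf of $P$ is, in $K$--theory, a combination $\sum m_i[Rg_{i\ast}\OO_{S_i}]$ with $S_i$ smooth projective. Take $z_w=\sum m_i\td(S_i)\cap[S_i]$, and pass to a finite cover to normalize the family. This gives \eqref{rep}.

\smallskip
\emph{Step 5: conclusion.}
Let $f$ be a perfect complex on the product of $Y^r$ with the stack of all triangles $\GG_s\to E\to F$. By \eqref{chambers} and \eqref{nowall}, its Euler characteristics at the endpoints $\phi_w$ and $\phi_v$ agree. By \eqref{end}, \eqref{rep} and Grothendieck--Riemann--Roch, this says
\[ \int_{P_+}\ch(f)\td(S)\td_+=\int_{P_-}\ch(f)\td(S)\td_-\ .\]
Multiplying $f$ by a class from $K_0(S)_\QQ$ removes $\td(S)$. On $P_+\sqcup P_-$, the span of the classes $\ch(f)$ is closed under products and under correspondences between powers of $Y$. Adams operations show that it is closed under taking homogeneous components. It therefore contains all tautological expressions, which proves (ii).
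\end{proof}

\subsection{Induction on the Mukai vector}

\begin{lemma}\label{form}
Let $\EE$ be a normalized family of semistable objects of class $w$ over a smooth projective base, and let $U$ be a tautological class of positive degree without legs. Then $U\cdot(\omega\bar\omega)^{n_w}=0$ in cohomology.
\end{lemma}

\begin{proof}
We may assume the base connected, and replace it by an alteration. Then over a dense open set, $\EE$ has a filtration with stable factors of classes $w_1,\dots,w_k$. On this set, $\omega$ is a sum of forms pulled back from smooth spaces of dimensions $2n_{w_i}$. The $w_i$ are positively proportional, so $n_w-\sum n_{w_i}\ge(k-1)^2$. If $k\ge2$, it follows that $\omega^{n_w}=0$.

If $k=1$, we may assume that the base maps onto a smooth projective model of its image in the good moduli space. This model has dimension at most $2n_w$, and $\omega$ is pulled back from it. So $(\omega\bar\omega)^{n_w}$ is zero or a multiple of the class of a general fibre. On such a fibre the family is constant up to a twist, and $U$ restricts to zero.
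\end{proof}

\begin{proof}[Proof of theorem \ref{taut}]
Call $w\ne0$ \emph{good} if $(\EE_w,z_w)$ is good, and \emph{very good} if moreover $\int_{z_w}(\omega\bar\omega)^{n_w}\ne0$. For primitive $w$, the tangent bundle of $M_w$ has class $2-\RHom(\EE,\EE)$, so $\td(M_w)$ is an invertible tautological class. Both notions are then equivalent to $M_w$ being good.

Let $w=u+v$ as before, with $u$ and $v$ good. Let $g$ be a tautological class without legs, and let $U$ be the virtual push--forward of $g\td_+$ to $S_w$. By lemma \ref{ext} and proposition \ref{wall}, $U$ is tautological and $(\EE_w,U\cap z_w)$ is good. If the constant term $U_0$ is non--zero, then $U^{-1}$ is tautological, and so $w$ is good. We obtain two rules.

\smallskip
(A) \emph{If $u$ is primitive and good, $v$ is very good and $u\cdot v=0$, then $w$ is very good.} Take $g=h_u\td_-^{-1}$. By lemma \ref{form}, proposition \ref{wall} and lemma \ref{ext}(iii),
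\[ U_0\int_{z_w}(\omega\bar\omega)^{n_w}=\int_{z_w}U(\omega\bar\omega)^{n_w}=\int_{P_-}h_u(\omega\bar\omega)^{n_w}\ne0\ .\]

(B) \emph{If $u$ is primitive and good, $v$ is good and not proportional to $u$, and $u\cdot w<0$, then $w$ is good.} Take $g=h_u^{2n_u}\xi^{-u\cdot w-1}$. Then $U_0\ne0$ by \eqref{segre}.

\smallskip
Write $(a,b)$ for $a\lambda_1+b\lambda_2$. Each deduction below is made simultaneously for all sign changes and permutations of the coordinates. By proposition \ref{sextic}, $(1,0)$ is good. Rule (A) shows in turn that
\[ (1,1)=(1,0)+(0,1)\ ,\qquad(2,0)=(1,1)+(1,-1)\ ,\qquad(2,1)=(0,1)+(2,0) \]
are very good.

Suppose that $(a,1)$ is good, with $a\ge2$. By (A), so is $(a+1,a-1)=(a,-1)+(1,a)$. Applying (B) repeatedly with $u=(-1,0)$ and $u=(0,-1)$, we find that $(a',b')$ is good whenever $1\le a'\le a+1$ and $1\le b'\le a-1$. This includes $(a+1,1)$. By induction on $a$, every primitive vector is good.
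\end{proof}

\section{Main result}

\begin{theorem}\label{main}
Let $(X,h)$ be of GM type and of dimension $2n$, with involution $\iota$. Then $X$ has an MCK decomposition $\hh(X)=\bigoplus_{d=0}^{2n}\hh^{2d}(X)$, preserved by $\iota$, such that the following hold with $t=\hh^2(X)^-(1)$.

(i) The motive $\hh^{2d}(X)^\pm$ is a direct summand of a sum of motives $t^{\otimes r}(-d)$, with $r\le\min(d,2n-d)$ and $(-1)^r=\pm1$. The motive $t(-1)$ is a direct summand of the motive of a surface.

(ii) One has $A^i_{(j)}(X)=0$ for $j>i$ and for $j$ odd. For all $s$,
\[ \iota^\ast=(-1)^s\ide\qquad\text{on }A^{2s}_{(2s)}(X)\text{ and on }A^{2n}_{(2s)}(X)\ .\]
\end{theorem}

\begin{proof}
First let $X=M_v$, and let $t$ be the motive $(Y,\pi,2)$ as before. By theorem \ref{markman} and \eqref{grr}, the identity of $\hh(X)$ is a linear combination of morphisms
\[ \hh(X)\xrightarrow{\ {}^tx'\ }t^{\otimes r}(-d)\xrightarrow{\ x\ }\hh(X)\ ,\]
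where $x,x'$ are monomials with $r$ legs, of degrees $d$ and $2n-d$. In particular $r\le\min(d,2n-d)$. Let $\Pi_{2d}$ be the sum of the terms with given $d$.

Let $y$ be a monomial of degree $e$ with $r'$ legs. The cycle ${}^tx'\circ y=\int_Xx'y$ has codimension $2(r+r')+e-d$. By theorem \ref{taut} it lies in $R_{r+r'}$, so it vanishes unless $e=d$. Since $\sum\Pi_{2d}=\ide$, we get
\begin{equation}\label{proj}
\Pi_{2e}\circ y=y\ ,\qquad\Pi_{2d}\circ y=0\quad(d\ne e)\ .
\end{equation}
Hence the $\Pi_{2d}$ are orthogonal idempotents. The realization of $\Pi_{2d}$ has image in $H^{2d}(X)$, so they form a Chow--K\"unneth decomposition. A product of monomials of degrees $d$ and $e$ is a monomial of degree $d+e$, so \eqref{proj} also gives multiplicativity.

By \eqref{sign}, $\iota^\ast$ commutes with $\Pi_{2d}$, and $\frac12(1\pm\iota^\ast)\Pi_{2d}$ is the sum of the terms with $(-1)^r=\pm1$. This proves the first assertion of (i).

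The anti--invariant part of $\Pi_2$ has the form $\tau_1\circ\nu$, with $\nu\circ\tau_1\in R_2=\QQ\ide_t$. As $\tau_1\ne0$, \eqref{proj} gives $\nu\circ\tau_1=\ide_t$. So $\tau_1$ identifies $t$ with $\hh^2(X)^-(1)$. Likewise, $\int_Xh^{2n-2}\tau_1^2$ is a multiple of $\pi$, and it is non--zero by the Hodge--Riemann relations. Thus
\begin{equation}\label{surf}
\ide_{t(-1)}\ \text{factors through}\ \cdot h^{2n-2}\colon\hh(X)\to\hh(X)(2n-2)\ .
\end{equation}

Now let $X$ be arbitrary. Place it in a smooth projective family over an irreducible base which dominates its moduli component. A very general fibre is of the form $M_v$. As an abstract scheme, it is isomorphic to the geometric generic fibre \cite[Lemma 2.1]{Vi}. Once $t$ is realized inside $\hh^2$, all the assertions above are identities between finitely many cycles on powers of that fibre. These cycles are defined over a finite extension of the function field. Specialization is compatible with products, pull--back, push--forward and cycle classes \cite[Section 20.3]{Fu}, so the same identities hold on $X$.

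Multiplication by $h^{2n-2}$ factors through the motive of a smooth complete intersection surface $\Sigma\subset X$. So \eqref{surf} makes $t(-1)$ a summand of $\hh(\Sigma)$, and (i) is proven.

It follows that $A^s(t^{\otimes r})$ is a summand of $A^{r+s}(\Sigma^r)$, which vanishes for $s>r$. By (i), $A^i_{(2s)}(X)^\pm$ is then a summand of a sum of groups $A^s(t^{\otimes r})$ with
\[ s\le r\le\min(i-s,\ 2n-i+s)\ ,\qquad(-1)^r=\pm1\ .\]
If $2s>i$, there is no such $r$. If $i=2s$ or $i=2n$, then necessarily $r=s$. This proves (ii).
\end{proof}

\begin{theorem}\label{cube}
Let $X$ be any double EPW cube, with the decomposition of theorem \ref{main}. Then
\[\begin{split}
\hh^2(X)(1)\cong\hh^{10}(X)(5)&\cong \one\oplus t\ ,\\
\hh^4(X)(2)\cong\hh^{8}(X)(4)&\cong \one^{\oplus2}\oplus t^{\oplus 2}\oplus\Sym^2t\ ,\\
\hh^6(X)(3)&\cong \one^{\oplus2}\oplus t^{\oplus2}\oplus t^{\otimes2}\oplus\Sym^3t\ ,
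\end{split}\]
and $\iota$ acts as $(-1)^r$ on the summands of degree $r$ in $t$.
\end{theorem}

\begin{proof}
By specialization, it suffices to treat $X=M_v$. Let $\mathcal T$ be the pseudo--abelian category generated by the objects $t^{\otimes r}$, with $R_{r+r'}$ as the space of morphisms $t^{\otimes r}\to t^{\otimes r'}$. The previous proof writes $\Pi_{2d}=\mu\circ\nu$, factoring through a sum of motives $t^{\otimes r}(-d)$ with $r\le3$. By proposition \ref{six}, $\nu\circ\mu$ is a morphism of $\mathcal T$. So $\hh^{2d}(X)(d)$, being the image of the idempotent $(\nu\circ\mu)^2$, is an object of $\mathcal T$. By \eqref{sign}, the action of $\iota$ on it is induced by $-\ide_t$, which commutes with all morphisms of $\mathcal T$.

By \eqref{inv}, the Hodge realization is fully faithful on the objects in question. It is therefore enough to verify the isomorphisms for Hodge structures. For varieties of $K3^{[3]}$ type one has \cite{GKLR}
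\[ H^4\cong\Sym^2H^2\oplus H^2(-1)\ ,\qquad H^6\cong\Sym^3H^2\oplus(\wedge^2H^2)(-1)\oplus\QQ(-3)\ .\]
Substitute $H^2(1)=\QQ\oplus T$, and use hard Lefschetz for $H^8$ and $H^{10}$.
\end{proof}

\begin{remark}
On the divisor considered in \cite{La}, the bigrading used there comes from a Hilbert scheme. We do not need to compare it with ours in order to recover \cite[Theorem 4.1]{La}. The group called $A^6_{(2)}(X)$ there lies in $h^4\cdot A^2_{hom}(X)$ by \cite[Corollary 3.5]{La}. By multiplicativity, the latter lies in our $A^6_{(2)}(X)$, where $\iota^\ast=-\ide$. This is the first statement of that theorem, and the second is deduced from the first in \cite{La}.
\end{remark}

\section{Some corollaries}

The quotient $D=X/\iota$ has Chow ring $A^\ast(D)=A^\ast(X)^+$ \cite[Example 8.3.12]{Fu}. When $X$ is a double EPW cube, $D$ is the EPW cube.

\begin{corollary}\label{cor}
Let $X$ be any variety of GM type, of dimension $2n$, and let $D=X/\iota$.

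(i) Let $a\in A^{2n}(D)$ be a product of cycles of codimension at most $3$, of which at most one has codimension $3$. Then $a$ is a multiple of $h^{2n}$.

(ii) Let $a\in A^{2n-1}(D)$ be a product of cycles of codimension at most $2$. Then $a$ is a multiple of $h^{2n-1}$.
\end{corollary}

\begin{proof}
By theorem \ref{main}(ii), invariant cycles of codimension at most $2$ have components of grade $j\le0$ only. Cycles of codimension $3$ have components of grade $j\le2$ only.

In case (i), $a$ is therefore an invariant element of $A^{2n}_{(0)}(X)\oplus A^{2n}_{(2)}(X)$. The second summand is anti--invariant, and the first is $\QQ h^{2n}$.

In case (ii), $a$ lies in $A^{2n-1}$ of the motive $\hh^{4n-2}(X)^+\oplus\hh^{4n}(X)$. By theorem \ref{main}(i), this motive is $\one(1-2n)\oplus\one(-2n)$. So the group in question is $\QQ h^{2n-1}$.
\end{proof}

\begin{corollary}\label{hard}
Let $X$ be any double EPW cube. Let $L\in A^1(X)$ have Beauville--Bogomolov square $q(L)\ne0$; for instance, let $L$ be ample. Then
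\[ \cdot L^{6-2i+j}\colon\ A^i_{(j)}(X)\ \to\ A^{6-i+j}_{(j)}(X) \]
is an isomorphism for $0\le2i-j\le6$.
\end{corollary}

\begin{proof}
In cohomology, let $e_x$ be multiplication by $x\in H^2$, and let $\Lambda_x$ be the dual Lefschetz operator. By \cite{LL}, the operator $f_x=q(x)\Lambda_x$ depends linearly on $x$, and
\[ [e_x,f_x]=q(x)\sum_d(2d-6)\Pi_{2d}\ .\]
Suppose $X=M_v$, and put $W=\hh^2(X)(1)$. Up to Tate twists, the multiplication $e\colon W\otimes\hh(X)\to\hh(X)$ is given by morphisms of $\mathcal T$, by proposition \ref{six}. The maps $f$ and $q$ are morphisms of Hodge structures, and so lift to $\mathcal T$ by \eqref{inv}. The displayed relation is an identity of morphisms $\Sym^2W\otimes\hh(X)\to\hh(X)$ involving at most $8$ factors $t$. By \eqref{inv}, it holds modulo rational equivalence. It then holds on every double EPW cube, by specialization.

A divisor $L$ is a morphism $\one\to W$. Evaluating at $L$ and dividing by $q(L)$, we obtain an action of $\mathfrak{sl}_2$ on $A^\ast(X)$ in which $L$ is the raising operator and $A^i_{(j)}(X)$ has weight $2i-j-6$. The corollary follows.
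\end{proof}

\end{document}
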